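\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Local rigidity of parabolic actions, their orbit foliations,\\ and boundary actions in real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected center-free simple Lie group of real rank one other than $PSL(2,\RR)$, $P$ a minimal parabolic subgroup, and $\Gamma$ a cocompact lattice. We prove that the action of $P$ on $\Gamma\bs G$, its orbit foliation, and the action of $\Gamma$ on $G/P$ are smoothly rigid under smooth perturbations which are small in the $C^1$-topology.
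\end{abstract}

\section{Introduction}

A cocompact lattice in a simple Lie group of higher rank acts on the Furstenberg boundary in a locally rigid way: every smooth action which is $C^1$-close to it is smoothly conjugate to it. This is a theorem of Katok and Spatzier \cite{KS}, preceded by work of Kanai \cite{Ka96}. Here we prove the corresponding statement in rank one, and apply it to actions of parabolic subgroups.

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space, and $G$ the identity component of its isometry group. Thus $G$ is $SO_+(n,1)$, $PU(n,1)$, $PSp(n,1)$ or $F_4^{-20}$. Write $G=KAN$ for an Iwasawa decomposition and $P=MAN$ for the corresponding minimal parabolic subgroup. A cocompact lattice $\Gamma$ of $G$ gives rise to three objects: the {\it standard $P$-action} on $\Gamma\bs G$ by right multiplication, its {\it orbit foliation} $\cF_\Gamma$, and the {\it boundary action} of $\Gamma$ on the sphere $S=G/P=\partial X$.

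Spaces of actions carry the compact-open $C^1$-topology. A foliation is {\it $C^1$-close} to $\cF_\Gamma$ if, on a fixed finite cover by foliation boxes, it is defined by submersions $C^1$-close to those defining $\cF_\Gamma$. As in \cite{As}, a {\it conjugacy} of $P$-actions is allowed to twist the action by an automorphism of $P$.

When $\dim X=2$, all three objects can be deformed by deforming the lattice, and Ghys \cite{Gh} showed that this accounts for all deformations of the foliation and of the boundary action. Suppose that $\dim X\geq 3$. For $G=SO_+(n,1)$ and torsion-free $\Gamma$, Asaoka \cite{As} proved that every $C^\infty$-small perturbation of the standard $P$-action is $C^\infty$-conjugate to it. For the foliation and the boundary action of the same groups, Yue \cite{Yu} obtained a partial result. Local rigidity was asserted by Kanai \cite{Ka99}, but a gap in the proof is pointed out in \cite{As}, where the problem is recorded as open. Fisher \cite[Conjecture 6.8]{Fi} asks whether boundary actions of lattices of $SU(n,1)$ are locally rigid. For general $G$, topological stability of the boundary action is known \cite{Su,KKL,BM,CINS}. We settle the smooth problem for all cocompact lattices.

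\begin{thm}\label{thm:main}
Suppose that $\dim X\geq 3$, and let $\Gamma$ be a cocompact lattice of $G$.
\begin{enumerate}
\item Every $C^\infty$ action of $P$ on $\Gamma\bs G$ which is sufficiently $C^1$-close to the standard action is $C^\infty$-conjugate to it.
\item Every $C^\infty$ foliation of $\Gamma\bs G$ which is sufficiently $C^1$-close to $\cF_\Gamma$ is mapped to $\cF_\Gamma$ by a $C^\infty$ diffeomorphism $C^0$-close to the identity.
\item Every $C^\infty$ action of $\Gamma$ on $S$ which is sufficiently $C^1$-close to the boundary action is conjugate to it by a $C^\infty$ diffeomorphism $C^0$-close to the identity.
\end{enumerate}
\end{thm}

This follows from a statement which involves no perturbation. A smooth action topologically conjugate to the boundary action amounts to a $\Gamma$-invariant $C^\infty$ structure on the topological manifold $\partial X$. Along the suitably normalized geodesic flow, the standard structure has expansion rates in $\{1,2\}$. We call a structure {\it pinched} if its rates differ from the standard ones by at most $1/(100\dim S)$. The precise definition is in Section \ref{sec:pinched}.

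\begin{thm}\label{thm:pinched}
If $\dim X\geq 3$, the only pinched $\Gamma$-invariant $C^\infty$ structure on $\partial X$ is the standard one.
\end{thm}

As in the work of Ghys and Kanai, the dynamics gives a geometric structure on the complement of each point $\eta$ of the sphere, and with it a family of straight lines. The difficulty is that this structure is not known to be differentiable in $\eta$. We replace differentiation by dimension theory. The jets of the lines through a given point in a given direction form a set of dimension less than $\dim S$. This forces many values of $\eta$ to share a line, and we deduce that every line closes up to a smooth circle. From these circles we build a contact Anosov flow with smooth splitting, to which the theorem of Benoist, Foulon and Labourie \cite{BFL} applies.

Several ingredients are borrowed. The use of the Schwarzian derivative comes from Ghys \cite{Gh}, and that of the Livschitz theorem to produce a contact flow from Asaoka \cite{As}. The dimension estimate is in the spirit of results on maps which factor through trees \cite{WY,Zu}. The proof of assertion 1 uses the blow-up argument familiar from Mostow rigidity. Quasi-isometries of orbits were applied to a similar problem in higher rank by Maruhashi \cite{Ma}. We do not know whether pinching can be dropped from Theorem \ref{thm:pinched}, and we do not treat non-uniform lattices.

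\section{Preliminaries}

\subsection{The group $G$ and its boundary}
Put $d=\dim S\geq 2$. Let $k$ be the dimension of the center of $N$, and put
\[
m=d-k,\qquad Q=m+2k,\qquad \eps=\frac1{100d}.
\]
If $X$ is real hyperbolic then $m=0$. Otherwise $k\in\{1,3,7\}$. The group $M$ is connected and acts irreducibly on $N/[N,N]$. Let $N^-$ be the horospherical subgroup opposite to $N$.

Scale $X$ so that its minimal curvature is $-4$. The geodesic flow $\varphi^t$ on $Y=T^1X=G/M$ then has the expansion rates $1$ and $2$, with multiplicities $m$ and $k$. For $w\in Y$, we write $w^+,w^-$ for the forward and backward endpoints of its geodesic, $\bar w$ for the opposite vector, and $w_n=\varphi^{-n}w$.

The action of $\Gamma$ on $\partial X$ is minimal. Moreover, {\it a continuous $\Gamma$-equivariant self-map $f$ of $\partial X$ is the identity}. Indeed, $f$ is not constant. So if $\gamma\in\Gamma$ has attracting and repelling points $\gamma^\pm$, there is $\xi\neq\gamma^-$ with $f(\xi)\neq\gamma^-$, and $f(\gamma^+)=\lim\gamma^nf(\xi)=\gamma^+$. The points $\gamma^+$ are dense.

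Let $\infty\in\partial X$ be the point fixed by $P$. We identify $\partial X\setminus\{\infty\}$ with $N$, on which $N$ acts by left translations and $MA$ by conjugation. A map of $N$ is {\it affine} if it is the composite of a left translation and an automorphism commuting with $A$.

\begin{thm}[Mostow \cite{Mo}, Pansu \cite{Pa}]\label{thm:Pansu}
Let $f:N\to N$ be the boundary map of a quasi-isometry of $X$ which fixes $\infty$. For almost every $x\in N$, the maps $a^{-1}\circ f(x)^{-1}\circ f\circ x\circ a$ converge locally uniformly to an automorphism of $N$ commuting with $A$, as $a\in A$ tends to infinity in the contracting direction.
\end{thm}

\subsection{Pinched smooth structures}\label{sec:pinched}
Let $\Sigma$ denote $\partial X$ equipped with a $\Gamma$-invariant $C^\infty$ structure. We say that $\Sigma$ is {\it pinched} if, for $w\in Y$, there are Euclidean norms $|\cdot|_w$ on $T_{w^+}\Sigma$ and orthogonal splittings $T_{w^+}\Sigma=H_w\oplus F_w$ with the following properties. They are continuous in $w$ and $\Gamma$-equivariant, $\dim H_w=m$, $\dim F_w=k$, the splitting is constant along each geodesic, and
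\begin{equation}\label{eq:pinch}
e^{(i-\eps)t}|v|_w\leq |v|_{\varphi^tw}\leq e^{(i+\eps)t}|v|_w\qquad(t\geq0),
\end{equation}
where $i=1$ for $v\in H_w$ and $i=2$ for $v\in F_w$.

A continuous $\Gamma$-invariant function of $w$, or of a pair $(w,w')$ ranging over a closed set of pairs at bounded distance, is bounded. We refer to this as {\it uniformity}. For example, if $w^+=w'^+$, then the norms at $\varphi^tw$ and $\varphi^tw'$ are comparable for $t\geq0$. Since $H_w$ consists of the vectors with $|v|_{\varphi^tw}=O(e^{3t/2})$, it depends only on $w^+$. We write $H_w=H(\xi)$ and $F_w=F(\xi,\eta)$, where $(\xi,\eta)=(w^+,w^-)$.

\begin{prop}\label{prop:open}
Let $\rho$ be a $C^\infty$ action of $\Gamma$ on $S$ sufficiently $C^1$-close to the boundary action. There is a homeomorphism $h$ close to the identity with $\rho(\gamma)\circ h=h\circ\gamma$ for all $\gamma\in\Gamma$. The pull-back $\Sigma$ of the smooth structure of $S$ by $h$ is pinched.
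\end{prop}
\begin{proof}
The first assertion is Sullivan's structural stability theorem \cite{Su}; see \cite{KKL,CINS} for complete proofs. Let $\Theta_\xi:T_\xi S\to T_{h(\xi)}S=T_\xi\Sigma$ be parallel transport along the short geodesic of the round metric. Fix a compactly supported continuous function $\chi\geq0$ on $Y$ with $\sum_\gamma\chi(\gamma w)=1$, and put
\[
L_w=\sum_{\gamma\in\Gamma}\chi(\gamma w)\,D\rho(\gamma)^{-1}\circ\Theta_{\gamma w^+}\circ D\gamma:\ T_{w^+}S\to T_{w^+}\Sigma .
\]
This family is equivariant, and is close to $\Theta_{w^+}$ on any given compact subset of $Y$. The standard structure satisfies (\ref{eq:pinch}) with $0$ in place of $\eps$ and with $G$-invariant norms. For these norms, $L_{\varphi^tw}^{-1}L_w$ is uniformly close to the identity when $|t|\leq1$.

Exponential dichotomies of linear cocycles persist under $C^0$-small perturbations \cite{SS}. Hence $\Sigma$ has a continuous invariant splitting, of the right dimensions, which satisfies (\ref{eq:pinch}) with $\eps/2$ up to a multiplicative constant. Replace $|v|_w^2$ on the summand of rate $i$ by $\int_\RR e^{-2it-2\eps|t|}|v|^2_{\varphi^tw}\,dt$, and declare the summands orthogonal. Then (\ref{eq:pinch}) holds.
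\end{proof}

\subsection{Normal forms}\label{sec:normal}
In this subsection $\Sigma$ is pinched and $\Gamma$ is torsion-free. We write $x=(x_1,x_2)$ for a point of $H_w\oplus F_w$.

\begin{prop}\label{prop:normal}
There is a $\Gamma$-equivariant family of $C^\infty$ diffeomorphisms $\Phi_w:T_{w^+}\Sigma\to\Sigma\setminus\{w^-\}$, continuous in $w$ for the compact-open $C^\infty$-topology, such that $\Phi_w(0)=w^+$, $D_0\Phi_w=\mathrm{id}$, and
\begin{equation}\label{eq:normal}
\Phi_w(x_1,x_2)=\Phi_{w_n}\bigl(x_1,\,x_2+q^n_w(x_1)\bigr)\qquad(n\geq0).
\end{equation}
Here $q^n_w:H_w\to F_w$ is a homogeneous quadratic map, of norm $O(e^{3\eps n})$ with respect to $|\cdot|_w$.
\end{prop}
\begin{proof}
By a partition of unity on $Y$, choose an equivariant continuous family of smooth Riemannian metrics on $\Sigma$. Let $\exp_w:T_{w^+}\Sigma\to\Sigma$ be their exponential maps. The local maps $\exp_{w_1}^{-1}\circ\exp_w$ form a $C^\infty$ extension of the homeomorphism $\varphi^{-1}$ of $\Gamma\bs Y$. It contracts the two summands at rates within $\eps$ of $-1$ and $-2$.

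The normal form theorem of Guysinsky and Katok \cite{GK}, in the form \cite[Theorem 4.3, Corollary 4.4]{Kal}, applies to such an extension when $\eps<1/4$. It gives a continuous family of local $C^\infty$ coordinate changes, tangent to the identity, after which the only nonlinear term is a quadratic map from the slow summand to the fast one. This is (\ref{eq:normal}) for $n=1$, on balls of a small fixed radius.

Put $q_w^n=\sum_{j<n}q^1_{w_j}$. Its norm is bounded as claimed, by (\ref{eq:pinch}). Formula (\ref{eq:normal}) for large $n$ extends $\Phi_w$ to $T_{w^+}\Sigma$. The images of the small balls under $\Phi_{w_n}$ miss $w^-$ and exhaust its complement. Indeed, seen from the foot point of $w_n$, a compact subset of $\Sigma\setminus\{w^-\}$ shrinks to $w^+$.
\end{proof}

Give the coordinates of $x_1$ weight $1$ and those of $x_2$ weight $2$. This defines the weighted degree of a polynomial and the weighted order of a partial derivative. The coordinate change in (\ref{eq:normal}) preserves weighted degrees. For a smooth map $f$ from $\Sigma\setminus\{w^-\}$ to a fixed normed space, let $\|f\|_{w,j}$ be the supremum, on the unit ball of $|\cdot|_w$, of the derivatives of $f\circ\Phi_w$ of weighted order $j$ along unit vectors of $H_w$ and $F_w$.

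\begin{lemma}\label{lem:degree}
Let $0\leq D\leq6$ be an integer. If $\|f\|_{w_n,j}=O(e^{(D+1/2)n})$ as $n\to\infty$ for each $j>D$, then $f\circ\Phi_w$ is a polynomial of weighted degree at most $D$.
\end{lemma}
\begin{proof}
Fix $x$. For large $n$, the point $(x_1,x_2+q^n_w(x_1))$ lies in the unit ball of $|\cdot|_{w_n}$. By (\ref{eq:normal}) and the chain rule, a derivative of $f\circ\Phi_w$ at $x$ of weighted order $j>D$ is a combination, with coefficients $O(e^{3\eps jn})$, of derivatives of $f\circ\Phi_{w_n}$ of weighted order at least $j$ along $|\cdot|_w$-unit vectors. By (\ref{eq:pinch}) it is $O(e^{(D+1/2-(1-4\eps)j)n})$. The exponent is negative, so the derivative vanishes.
\end{proof}

The next fact is due to Kalinin and Sadovskaya \cite{KaS} in the setting of foliations.

\begin{lemma}\label{lem:transition}
If $w^-=w'^-$, then $\Phi_{w'}^{-1}\circ\Phi_w(x_1,x_2)=(p_1(x_1),Bx_2+p_2(x_1))$, where $B$ is linear and $p_i$ is a polynomial of degree at most $i$.
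\end{lemma}
\begin{proof}
The distance from $w_n$ to $w'_n$ is bounded. So $\|\Phi_{w'_n}^{-1}\|_{w_n,j}$ is bounded when values are measured by $|\cdot|_{w'_n}$. The first components of $\Phi_{w'_n}^{-1}$ and $\Phi_{w'}^{-1}$ agree, and Lemma \ref{lem:degree} applies to them with $D=1$. The second components then differ by a polynomial of weighted degree at most $2$, so the lemma applies to that of $\Phi_{w'}^{-1}$ with $D=2$.
\end{proof}

An {\it $\eta$-line} is the image under $\Phi_w$, where $w^-=\eta$, of a straight line parallel to $F_w$. By Lemma \ref{lem:transition}, the $\eta$-lines and their affine parameters do not depend on $w$. Adding $\eta$ to an $\eta$-line gives a simple closed curve, which we call an {\it $\eta$-circle}. Each nonzero $v\in F(\xi,\eta)$ is tangent to exactly one $\eta$-line, namely $\tau\mapsto\Phi_w(\tau v)$ with $(w^+,w^-)=(\xi,\eta)$. This point depends continuously on $(\xi,\eta,v)$ and $\tau\in[-\infty,\infty]$. Continuity at $\tau=\pm\infty$ holds because $\Phi_w^{-1}$ is also continuous in $w$.

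\subsection{Anosov flows}
We need two known results.

\begin{thm}[The $C^\infty$ Livschitz theorem \cite{LMM}]\label{thm:Liv}
For a transitive $C^\infty$ Anosov flow on a closed manifold, a $C^\infty$ function with zero integral over every closed orbit is the derivative along the flow of a $C^\infty$ function.
\end{thm}

\begin{thm}[Benoist, Foulon and Labourie \cite{BFL}]\label{thm:BFL}
Suppose that a $C^\infty$ Anosov flow on a closed manifold is the Reeb flow of a contact form, and that its strong stable and unstable subbundles are $C^\infty$. Up to finite covers and a $C^\infty$ time change, it is $C^\infty$-conjugate to the geodesic flow of a closed locally symmetric manifold of negative curvature.
\end{thm}

\subsection{Dimension theory}
A {\it continuum} is a nonempty compact connected metric space. We will use the {\it boundary bumping theorem}: every component of a proper closed subset $E$ of a continuum meets the boundary of $E$ \cite{Na}.

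\begin{lemma}\label{lem:top}
Let $J:\RR^d\to\RR^\nu$ be a continuous map whose image has Hausdorff dimension less than $d$. Suppose that every continuum on which $J$ is constant is an arc or a point. Then no component of a fiber of $J$ is compact.
\end{lemma}
\begin{proof}
A compact component of a fiber has a bounded open neighborhood $O$ whose boundary misses that fiber. The set $U=O\setminus J^{-1}(J(\partial O))$ is open and nonempty, and $J:U\to J(U)$ is proper. Extend it to the one-point compactifications, and take the monotone-light factorization $U^+\to Z\to J(U)^+$ \cite{Na}. Here $Z$ is compact and metrizable, the first map collapses the components of the fibers, and the second has totally disconnected fibers.

Topological dimension is at most Hausdorff dimension, and it is not lowered by a map of compact metric spaces with totally disconnected fibers \cite[Chapters VI, VII]{HW}. So $\dim Z\leq d-1$, and the \v Cech cohomology group $\check H^d(Z)$ vanishes. The fibers of $U^+\to Z$ are arcs or points. By the Vietoris--Begle theorem, $H^d_c(U)=\check H^d(U^+)=0$. This is false for a nonempty open subset of $\RR^d$.
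\end{proof}

\section{Proof of Theorem \ref{thm:main}}
In this section we assume Theorem \ref{thm:pinched}. Together with Proposition \ref{prop:open}, it gives assertion 3. We deduce assertion 2, and then assertion 1.

\subsection{Reduction to the boundary action}
Let $\cF'$ be $C^1$-close to $\cF_\Gamma$, and lift both foliations to $G$. The cosets $gK$ are transverse to the cosets $gP$ and meet them in the cosets $gM$. So $\cF'$ cuts out on the cosets $gK$ a foliation $\mathcal M'$ of $G$, which is $C^1$-close to the fibers of $\pi:G\to G/M$.

We first show that $\mathcal M'$ is a fibration. Use the cosets $gN^-$, with a left-invariant metric, as transversals to $\cF'$. Fix a loop $\lambda$ in $M$ based at $1$. Let $\delta(g)$ be the distance from $g$ to its image under the $\cF'$-holonomy along $g\lambda$. This function is uniformly small. Fix $a\in A$ such that $y\mapsto a^{-1}ya$ expands $N^-$ by a factor of at least $3$. The $\cF'$-holonomy along the $A$-orbit from $g$ to $ga$ expands by at least $2$ near $g$. Since $A$ commutes with $M$, it intertwines the holonomies along $g\lambda$ and $ga\lambda$. It therefore sends $g$ to a point $g'$ with $\delta(g')\geq2\delta(g)$. Hence $\delta=0$.

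Applying this to finitely many generators of $\pi_1(M)$, we see that each leaf of $\mathcal M'$ is a small graph over a fiber of $\pi$. As in the stability theorem for fibrations \cite{LR}, these leaves are the fibers of an equivariant submersion $\pi':G\to G/M$ which is $C^1$-close to $\pi$. Explicitly, intersecting the leaves with an invariant locally finite family of local sections of $\pi$ gives local submersions. One averages them by the center of mass, with weights constant on the leaves.

Move each $g\in G$ along the horizontal lift, for an invariant connection, of the short geodesic from $\pi(g)$ to $\pi'(g)$. This is a $\Gamma$-equivariant diffeomorphism $C^1$-close to the identity. After applying it, we may assume that $\cF'$ is the pull-back of a $\Gamma$-invariant foliation of $G/M=X\times S$, close to the foliation with leaves $X\times\{\xi\}$.

This foliation is transverse to the compact fibers $\{x\}\times S$. So its leaves are graphs $x\mapsto(x,\zeta_x(\xi))$, where $\zeta_x$ is a diffeomorphism of $S$, equal to the identity at a base point $o\in X$. The action of $\Gamma$ on the leaves is an action on $S$ which is $C^1$-close to the boundary action. Let $h$ be the conjugacy of assertion 3. Then $(x,\xi)\mapsto(x,\zeta_x(h(\xi)))$ is an equivariant diffeomorphism, $C^0$-close to the identity, which maps the product foliation to the perturbed one. Lifting it to $G$ along short geodesics as before proves assertion 2.

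\subsection{Actions with the standard orbit foliation}
Let $\rho$ be a $P$-action $C^1$-close to the standard one. It is locally free, and its orbit foliation is $C^1$-close to $\cF_\Gamma$. By assertion 2, we may assume instead that $\rho$ has the orbit foliation $\cF_\Gamma$ and is $C^0$-close to the standard action.

Since $M$ is a deformation retract of $P$, the action $\rho$ lifts to an action on $G$ which commutes with $\Gamma$. Each orbit map $P\to gP$ is a covering whose restriction to $M$ is homotopic to the standard inclusion, so it is a diffeomorphism. Write $\rho(g,p)=g\,c_g(p)$. The diffeomorphism $c_g$ of $P$ depends only on $\Gamma g$, and $c_g(pp')=c_g(p)c_{\rho(g,p)}(p')$. By compactness of $\Gamma\bs G$, the maps $c_g$ are uniformly bi-Lipschitz for a left-invariant metric. Since $P$ is equivariantly quasi-isometric to $X$, they induce homeomorphisms $f_g$ of $\partial X$. These depend continuously on $\Gamma g$ by the Morse lemma, and
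\begin{equation}\label{eq:fg}
f_g\circ p=c_g(p)\circ f_{\rho(g,p)}\qquad(p\in P).
\end{equation}

\begin{lemma}
The map $f_1$ normalizes $P$, and $f_g\in Pf_1$ for every $g\in G$.
\end{lemma}
\begin{proof}
By (\ref{eq:fg}), $g\mapsto gf_g(\infty)$ descends to a continuous equivariant self-map of $\partial X$. This is the identity, so every $f_g$ fixes $\infty$.

Fix $g$ and take $x$ as in Theorem \ref{thm:Pansu}. By (\ref{eq:fg}) we have $f_{\rho(g,xa)}=p_a\circ L_a$, where $p_a\in P$ and $L_a$ converges to an affine map. Along a subsequence, $\Gamma\rho(g,xa)$ converges to some $\Gamma g'$. Then $p_a$ converges too, and $f_{g'}$ is affine. The set of $g$ for which $f_g$ is affine is closed, and invariant under $\Gamma$ and $\rho$. By minimality it is all of $G$.

Let $\sigma_0$ be the unique $M$-invariant conformal structure on the vector space $N/[N,N]$, and $\sigma(g)$ its image under $f_g$. By (\ref{eq:fg}), $\sigma(gp)=p^{-1}\sigma(g)$ for all $p\in P$. The group $A$ acts trivially on conformal structures, and has a dense orbit in $\Gamma\bs G$ by Moore's ergodicity theorem. So $\sigma$ is constant. It is then $M$-invariant, and equal to $\sigma_0$.

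An affine map which preserves $\sigma_0$ extends to an isometry of $X=AN$ fixing $\infty$. The group of these isometries has the identity component $P$. Since $G$ is connected, the lemma follows.
\end{proof}

Put $\theta(p)=f_1pf_1^{-1}$ and $\Psi(g)=g\cdot(f_gf_1^{-1})$. Then (\ref{eq:fg}) gives $\Psi(\rho(g,p))=\Psi(g)\theta(p)$. After twisting $\rho$, we may assume that $\theta$ is the identity. So $\Psi$ is a continuous $\Gamma$-equivariant isomorphism between two smooth principal $P$-bundle structures on $G\to S$. The following lemma finishes the proof of assertion 1.

\begin{lemma}
$\Psi$ is a $C^\infty$ diffeomorphism.
\end{lemma}
\begin{proof}
Take $\gamma\in\Gamma$ and $g\in G$ such that $z=g^{-1}\gamma g$ lies in $MA$ and contracts $N^-$ by conjugation. For $y\in N^-$, put $y_j=z^jyz^{-j}$. Define a continuous map $\beta$ and a smooth map $c$ from $N^-$ to $P$ by
\[
\Psi^{-1}(gy)=\rho(gy,\beta(y)),\qquad \gamma gy=\rho(gy_1,c(y)).
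\]
Equivariance gives $c(y)\beta(y)=\beta(y_1)z$. Hence $\beta_0=\beta(1)^{-1}\beta$ satisfies $\beta_0(y)=E(y)\,z^{-1}\beta_0(y_1)z$, where $E$ is smooth and $E(1)=1$. The map $\mathrm{Ad}(z^{-1})$ does not expand the Lie algebra of $P$. So $z^{-n}\beta_0(y_n)z^n\to1$, and
\[
\beta_0(y)=\prod_{j\geq0}z^{-j}E(y_j)z^j .
\]
On compact sets the factors tend to $1$ exponentially fast, with all their derivatives. Therefore $\beta$ is smooth, and $\Psi$ is a diffeomorphism over a nonempty open subset of $S$. The $\Gamma$-translates of this set cover $S$.
\end{proof}

\section{Proof of Theorem \ref{thm:pinched}}
Let $\Sigma$ be pinched. Passing to a subgroup of finite index, we assume that $\Gamma$ is torsion-free.

\subsection{Closing up the lines}
The following is the main step of the proof.

\begin{prop}\label{prop:circle}
An $\eta$-circle is a $\xi$-circle for each of its points $\xi$.
\end{prop}

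Fix $\xi\in\Sigma$ and a nonzero $e\in T_\xi\Sigma/H(\xi)$. For $\eta\neq\xi$, let $e_\eta\in F(\xi,\eta)$ be the lift of $e$. Let $\ell_\eta$ be the affinely parametrized $\eta$-line with $\ell_\eta(0)=\xi$ and $\ell_\eta'(0)=e_\eta$, and let $C_\eta$ be the corresponding $\eta$-circle. Choose coordinates $(t,z)\in\RR\times\RR^{d-1}$ centered at $\xi$, with $dt=0$ on $H(\xi)$ and $dt(e)=1$. Near $\xi$, the line $\ell_\eta$ is a graph $z=f_\eta(t)$. Let $J(\eta)$ be the $(Q+1)$-jet of $f_\eta$ at $0$. Then $J$ is a continuous map from $\Sigma\setminus\{\xi\}\cong\RR^d$ to a Euclidean space.

\begin{lemma}\label{lem:jets}
Let $L\subset\Sigma\setminus\{\xi\}$ be compact.
\begin{enumerate}
\item The Hausdorff dimension of $J(L)$ is at most $(3d-1)/(3-9\eps)$, which is less than $d$.
\item If $L$ is a continuum on which $J$ is constant, then the lines $\ell_\eta$, $\eta\in L$, have a common open subarc containing $\xi$.
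\end{enumerate}
\end{lemma}
\begin{proof}
Let $w(\eta)$ be the vector with endpoints $(\xi,\eta)$ on a fixed strong stable leaf of $\varphi^t$. Put $r=e^{-n}$, with $n$ large. The map $\varphi^{-n}$ expands this leaf and multiplies its volume by $r^{-Q}$. So $L$ is a union of $O(r^{-Q})$ sets, which we call {\it cells}, on each of which the vectors $w(\eta)_n$ are within distance $1$ of one another.

Take $\eta,\eta'$ in one cell, put $w=w(\eta)$ and $w'=w(\eta')$, and consider
\[
\sigma(\tau)=(\sigma_1(\tau),\sigma_2(\tau))=\Phi_{w_n}^{-1}(\ell_{\eta'}(\tau))=\Phi_{w_n}^{-1}\circ\Phi_{w'_n}(\tau e_{\eta'})\qquad(|\tau|\leq1).
\]
By uniformity, $\Phi_{w_n}^{-1}\circ\Phi_{w'_n}$ has bounded derivatives on a ball of fixed radius. Also $|e_{\eta'}|_{w'_n}=O(r^{2-\eps})$. Hence
\begin{equation}\label{eq:sigma}
|\sigma^{(j)}(\tau)|_{w_n}=O(r^{(2-\eps)j})\qquad(j\geq1).
\end{equation}
Passing from $|\cdot|_{w_n}$ to $|\cdot|_w$ multiplies the norms of the two components by at most $r^{-1-\eps}$ and $r^{-2-\eps}$. From now on we use $|\cdot|_w$.

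1. We have $\sigma'(0)=e_{\eta'}=(a_1,e_\eta)$ for some $a_1\in H(\xi)$. By (\ref{eq:sigma}),
\[
\sigma_1(\tau)=a_1\tau+O(r^{3-3\eps}),\qquad \sigma_2(\tau)=e_\eta\tau+a_0\tau^2+O(r^{4-4\eps}),
\]
where $a_1=O(r^{1-2\eps})$, $a_0=O(r^{2-3\eps})$, and the errors are measured in the $C^{Q+1}$-norm. By (\ref{eq:normal}), $\Phi_w^{-1}\circ\ell_{\eta'}=(\sigma_1,\sigma_2-q^n_w(\sigma_1))$. Since $q_w^n=O(r^{-3\eps})$, we obtain
\begin{equation}\label{eq:approx}
\Phi_w^{-1}(\ell_{\eta'}(\tau))=(a_1\tau,\ e_\eta\tau+a_2\tau^2)+O(r^{3-9\eps}),\qquad a_2=O(r^{2-7\eps}).
\end{equation}
Let $\beta e_\eta$ be the orthogonal projection of $a_2$ to $\RR e_\eta$. Substituting $\tau-\beta\tau^2$ for $\tau$ replaces $a_2$ by $a_2-\beta e_\eta$, and adds errors $O(r^{3-9\eps})$ and $O(r^{4-14\eps})$. So, after reparametrization, (\ref{eq:approx}) holds near $0$ with $a_2$ orthogonal to $e_\eta$.

Fix $\eta$ and let $\eta'$ run over its cell. The pair $(a_1,a_2)$ stays in the product of an $m$-ball of radius $O(r^{1-2\eps})$ and a $(k-1)$-ball of radius $O(r^{2-7\eps})$. This product is covered by $O(r^{-2m-(k-1)})$ balls of radius $r^{3-9\eps}$. The jet $J(\eta')$ is a uniformly Lipschitz function of the $(Q+1)$-jet of the curve (\ref{eq:approx}). Since $Q+2m+k-1=3d-1$, the set $J(L)$ is covered by $O(r^{-(3d-1)})$ sets of diameter $O(r^{3-9\eps})$.

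2. If $J(\eta)=J(\eta')$, then $\sigma$ modulo $\RR e_\eta$ has zero $(Q+1)$-jet at $0$. By (\ref{eq:sigma}), $\sigma$ lies within $O(r^{(2-\eps)(Q+2)-2-\eps})$ of the line $\RR e_\eta$. So $\Phi_w^{-1}\circ\ell_{\eta'}$ lies within $O(r^{Q+1})$ of this line. It follows that $|f_\eta-f_{\eta'}|=O(r^{Q+1})$ on an interval $[-t_0,t_0]$ which depends only on $L$. Thus the connected subset $\{f_\eta\mid\eta\in L\}$ of $C^0([-t_0,t_0],\RR^{d-1})$ is covered by $O(r^{-Q})$ sets of diameter $O(r^{Q+1})$. Its diameter is $O(r)$ for all small $r$, so it is a point.
\end{proof}

\begin{lemma}\label{lem:continuation}
If $J$ is constant on a continuum $L\subset\Sigma\setminus\{\xi\}$, then $C_\eta$ is the same for all $\eta\in L$. In particular, $L$ is an arc or a point.
\end{lemma}
\begin{proof}
Call $\ell_\eta([0,s])$ and $\ell_\eta([-s,0])$, for $0\leq s<\infty$, the {\it initial arcs of $\eta$}. They do not contain $\eta$. Let $I$ be an initial arc of $\eta_0\in L$.

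First let $L'\subset L$ be a continuum which contains $\eta_0$ and misses $I$. We claim that $I$ is an initial arc of every $\eta\in L'$. Consider the subarcs of $I$ starting at $\xi$ which have this property. There is a largest one, because an $\eta$-line ends only at $\eta\notin I$. At its endpoint $\xi'$, the lines $\ell_\eta$, $\eta\in L'$, have the same $(Q+1)$-jet as unparametrized curves. By Lemma \ref{lem:jets}(2), applied at $\xi'$, they continue together beyond $\xi'$. So the subarc is all of $I$.

Next suppose only that the endpoint of $I$ is not in $L$. The set $L_I$ of those $\eta\in L$ which have $I$ as an initial arc is then closed, by the continuity noted at the end of Section \ref{sec:normal}. It is disjoint from $I$. If the component of $\eta_0$ in $L_I$ were not $L$, boundary bumping would give a strictly larger continuum $L'\subset L$ which still misses $I$. By the claim, $L'\subset L_I$, a contradiction. So $L_I=L$, and $I$ misses $L$.

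It follows that $C_\eta\setminus L$ is a connected set independent of $\eta\in L$. Hence $L_\eta=C_\eta\cap L$ is an arc or a point, and it contains $\eta$. Apply the same conclusion to the continuum $L_\eta$. For $\eta'\in L_\eta$ we get $C_{\eta'}\setminus L_\eta=C_\eta\setminus L_\eta$. So $C_{\eta'}\subset C_\eta$, and these two simple closed curves coincide. Finally, an endpoint $\zeta$ of the open arc $C_\eta\setminus L$ belongs to every $L_\eta$. Therefore $C_\eta=C_\zeta$ for all $\eta\in L$, and $L\subset C_\zeta\setminus\{\xi\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
Let $C$ be an $\eta$-circle and $\xi\in C\setminus\{\eta\}$. Choose $e$ so that $C=C_\eta$. By Lemmas \ref{lem:jets}, \ref{lem:continuation} and \ref{lem:top}, the component $L$ of $\eta$ in its $J$-fiber is not compact. So $L\cup\{\xi\}$ is a continuum. Apply boundary bumping to the complements of small balls around $\xi$. We find points $\eta_i\to\xi$, each joined to $\eta$ by a continuum in $L$. By Lemma \ref{lem:continuation}, $C$ is an $\eta_i$-circle.

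Fix a nonzero vector $v$ tangent to $C$ at a point other than $\xi$ and $\eta$. For large $i$, $C$ is the $\eta_i$-circle tangent to $v$. By continuity it is the $\xi$-circle tangent to $v$.
\end{proof}

From now on we simply speak of {\it circles}. They are smooth closed curves.

\begin{lemma}\label{lem:det}
If $\gamma\in\Gamma$ fixes two distinct points $\xi$ and $\eta$, then the maps $B=D\gamma|_{F(\xi,\eta)}$ and $B'=D\gamma|_{F(\eta,\xi)}$ satisfy $|\det B\cdot\det B'|=1$.
\end{lemma}
\begin{proof}
We first compare the affine parameters on an arbitrary circle $C$. For $\xi\in C$ and $\eta,\eta'\in C\setminus\{\xi\}$, let $s(\eta,\eta')$ be the Schwarzian derivative at $\xi$ of the affine parameter of $C\setminus\{\eta'\}$ with respect to that of $C\setminus\{\eta\}$. It is a quadratic form on $T_\xi C$, and $s(\eta,\eta'')=s(\eta,\eta')+s(\eta',\eta'')$.

Take $w$ with endpoints $(\xi,\eta)$. Since $C$ is a $\xi$-circle, we can write $\eta'=\Phi_{\bar w}(y)$ with $y\in T_\eta C\subset F(\eta,\xi)$. By uniformity, $s(\eta,\eta')(v)=O(|v|_w^2)$ whenever $|y|_{\bar w}\leq1$. For small $y$, apply this to $w_n$, where $n$ is the largest integer with $e^{(2+\eps)n}|y|_{\bar w}\leq1$. We get $s(\eta,\eta')=O(e^{-2(2-\eps)n})=o(|y|_{\bar w})$. By additivity, $s(\eta,\cdot)$ has zero derivative everywhere on $C\setminus\{\xi\}$. Hence $s=0$, and the affine parameters on $C$ are locally related by M\"obius maps.

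By Proposition \ref{prop:circle}, $\Phi_{\bar w}^{-1}\circ\Phi_w$ restricts to a diffeomorphism $\iota:F(\xi,\eta)\setminus\{0\}\to F(\eta,\xi)\setminus\{0\}$ which maps rays to rays. On each ray it is a M\"obius map exchanging $0$ and $\infty$. So $\iota(\tau v)=\tau^{-1}\iota(v)$ for $\tau>0$, and $|\det D_v\iota|$ is comparable to $|v|^{-2k}$.

If $\gamma$ fixes $\xi$ and $\eta$, then $\iota\circ B^n=B'^n\circ\iota$. Taking Jacobians, we see that $|B^nv|^{2k}$ is comparable to $|\det B/\det B'|^n$, uniformly in $n$ and in unit vectors $v$. Hence $|\det B|^2=|\det B/\det B'|$.
\end{proof}

\subsection{Smoothness of the slow distribution}

\begin{prop}\label{prop:H}
The subbundle $H$ of $T\Sigma$ is $C^\infty$.
\end{prop}

There is nothing to prove when $m=0$. In this subsection we assume that $m>0$, so that $k$ is odd.

For $w$ with endpoints $(\xi,\eta)$, define the {\it chain} $\Lambda(\xi,\eta)=\Phi_w(F_w)\cup\{\eta\}$. It is the union of all circles through $\xi$ and $\eta$, so it is symmetric in $\xi$ and $\eta$. In the chart $\Phi_w$, the chains $\Lambda(\cdot,\eta)$ are the level sets of $x_1$. Hence a chain is determined by any two of its points. It is a smooth closed submanifold, and $T_\xi\Lambda(\xi,\eta)=F(\xi,\eta)$.

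\begin{lemma}\label{lem:chain}
The chain $\Lambda(\xi,\eta)$, and hence $F(\xi,\eta)$, depends smoothly on $(\xi,\eta)$.
\end{lemma}
\begin{proof}
Let $(\xi,\eta)$ be close to $(\xi_0,\eta_0)$. Near a point of $\Lambda(\xi_0,\eta_0)\setminus\{\xi_0,\eta_0\}$, write $\Lambda(\xi,\eta)$ as the graph of $z\mapsto f(\xi,\eta,z)$ in fixed coordinates. By Proposition \ref{prop:normal}, all partial derivatives of $f$ in $(\xi,z)$ exist and are jointly continuous. By symmetry, the same holds for those in $(\eta,z)$. So $f$ is smooth, by elliptic regularity for the operators $\sum_i\partial_i^{2j}$.

We can now choose two further points $\xi',\eta'$ of the chain which depend smoothly on $(\xi,\eta)$. The equality $\Lambda(\xi,\eta)=\Lambda(\xi',\eta')$ gives smoothness near $\xi_0$ and $\eta_0$ as well.
\end{proof}

Fix $w$ with endpoints $(\xi,\eta)$. For $\eta'\neq\xi$, let $\kappa(\eta'):T_\xi\Sigma/H(\xi)\to T_\xi\Sigma$ be the linear section with image $F(\xi,\eta')$.

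\begin{lemma}\label{lem:kappa}
There is a linear map $\dot\kappa:H(\eta)\to\Hom(T_\xi\Sigma/H(\xi),H(\xi))$ such that $\kappa(\Phi_{\bar w}(y_1,y_2))=\kappa(\eta)+\dot\kappa(y_1)$. The map $\dot\kappa(y)$ is injective for every $y\neq0$.
\end{lemma}
\begin{proof}
The map $\kappa-\kappa(\eta)$ takes values in $\Hom(T_\xi\Sigma/H(\xi),H(\xi))$. By Lemma \ref{lem:chain} and uniformity, its seminorms $\|\cdot\|_{(\bar w)_n,j}$, $j\geq1$, are bounded when values are measured by the operator norm of $|\cdot|_{\varphi^nw}$. For a fixed norm they are therefore $O(e^{(1+2\eps)n})$. Lemma \ref{lem:degree} with $D=1$ gives the first assertion.

Let $y\in H(\eta)$ be nonzero, and put $\eta_s=\Phi_{\bar w}(sy)$. The derivative of $F(\cdot,\eta_s)$ at $s=0$ is a section of $\Hom(F,T\Sigma/F)$ over $\Sigma\setminus\{\eta\}$. In the chart $\Phi_w$ it becomes a map $\dot F$ with values in $\Hom(F_w,H_w)$. By (\ref{eq:normal}), the chart $\Phi_{w_n}$ gives the same values. By uniformity, $\|\dot F\|_{w_n,j}=O(|y|_{\varphi^n\bar w})=O(e^{(1+\eps)n})$ for the operator norm of $|\cdot|_{w_n}$. For a fixed norm this is $O(e^{3\eps n})$. By Lemma \ref{lem:degree}, $\dot F$ is constant. Its value is $\dot\kappa(y)$, where $F_w$ is identified with $T_\xi\Sigma/H(\xi)$.

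In the chart $\Phi_w$, write $\Lambda(\xi,\eta_s)$ over a large ball as a graph $x_1=f_s(x_2)$. We have $f_0=0$, $f_s(0)=0$ and $\partial_sDf_s|_{s=0}=\dot\kappa(y)$. So the normal variation of these chains is $\partial_sf_s(x_2)|_{s=0}=\dot\kappa(y)x_2$. On the other hand, they are the level sets $y_1=sy$ in the chart $\Phi_{\bar w}$. Hence their normal variation vanishes nowhere outside $\xi$.
\end{proof}

For each $e\neq0$, the map $y\mapsto\dot\kappa(y)e$ is thus an isomorphism $H(\eta)\to H(\xi)$. If $v\in T_\xi\Sigma\setminus H(\xi)$ has class $e$, the equation $(\kappa(\eta)+\dot\kappa(y_1))e=v$ has a unique solution $y_1$, which is rational in $v$. So $v$ is tangent to a unique chain $\Lambda_v$. The projection $(\xi,\eta,v)\mapsto(\xi,v)$, defined for nonzero $v\in F(\xi,\eta)$, is a submersion onto $T\Sigma\setminus H$. Hence $\Lambda_v$ depends smoothly on $(\xi,v)$.

\begin{lemma}\label{lem:rational}
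Over a coordinate ball of $\Sigma$ there is a smooth vector-valued function $R(\xi,v)$, defined for $v\notin H(\xi)$, with the following properties. Each $R(\xi,\cdot)$ is rational, of degree bounded independently of $\xi$. The points at which it has no finite limit span $H(\xi)$.
\end{lemma}
\begin{proof}
Suppose that $k>1$. Let $R(\xi,v)$ be the matrix of the orthogonal projection onto $T_\xi\Lambda_v$. It is rational of bounded degree. Take a nonzero $v_1\in H(\xi)$, and define $y_e$ for $e\neq0$ by $\dot\kappa(y_e)e=v_1$. For $v=v_1+s\kappa(\eta)e$, the space $T_\xi\Lambda_v$ is the image of $s\kappa(\eta)+\dot\kappa(y_e)$. As $s\to0$, it tends to the image of $\dot\kappa(y_e)$.

Let $e,e'$ be linearly independent. Then so are $y_e,y_{e'}$, by Lemma \ref{lem:kappa}. If $R(\xi,\cdot)$ had a limit at $v_1$, then $\dot\kappa(y_e)$ and $\dot\kappa(y_{e'})$ would have the same $k$-dimensional image. Since $k$ is odd, a nontrivial real combination of them would be singular. This contradicts Lemma \ref{lem:kappa}.

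Suppose that $k=1$, so that chains are circles. Put $R(\xi,v)=v\wedge a$, where $a$ is the acceleration at $\xi$ of any parametrization of $\Lambda_v$ with velocity $v$. It is homogeneous of degree $3$ in $v$. Regarded as a map into $\bigwedge^2T_\xi\Sigma$, it changes by a cubic polynomial in $v$ under a change of coordinates.

Fix $e\neq0$ and put $f(\eta')=R(\xi,\kappa(\eta')e)$. Let $f_n$ be the same function computed in the chart $\Phi_{\varphi^nw}$. By Lemma \ref{lem:kappa}, $f-f_n$ has weighted degree at most $3$ in the chart $\Phi_{\bar w}$. By uniformity, $\|f_n\|_{(\bar w)_n,j}=O(|e|^3_{\varphi^nw})=O(e^{(6+3\eps)n})$ when values are measured by $|\cdot|_{\varphi^nw}$, and hence also for the smaller norm $|\cdot|_w$. By Lemma \ref{lem:degree}, $R(\xi,\cdot)$ is a polynomial of degree at most $6$ on the affine hyperplane of vectors of class $e$. Therefore $R(\xi,v)=p(v)/\vartheta(v)^3$, where $p$ is a homogeneous polynomial of degree $6$ and $\vartheta$ is a linear form with kernel $H(\xi)$.

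It remains to show that $R(\xi,\cdot)$ is not a polynomial, for then it has a pole along $H(\xi)$. The set of $\xi$ where it is a polynomial is defined by $D_v^4R=0$. So it is closed, independent of coordinates, and $\Gamma$-invariant. If it were nonempty, it would be $\Sigma$. The coefficients of the cubic $R(\xi,\cdot)$ would then be continuous in $\xi$, and the curvatures $|R(\xi,v)|/|v|^3$ of all circles would be bounded on a compact coordinate ball. But such a ball contains arbitrarily small circles: apply to a given circle the powers of an element of $\Gamma$ whose attracting point is inside the ball and whose repelling point is off the circle. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
Consider the pairs $(p,q)$ of polynomials, of degree at most a fixed large number, such that $q$ is scalar and $qR(\xi,\cdot)=p$. They form a nonzero vector space. Near a point $\xi$ where its dimension is minimal, it is defined by evaluating the equation at finitely many fixed vectors $v$, and so it varies smoothly. On an open set we can therefore write $R(\xi,\cdot)=p_\xi/q_\xi$, with coefficients smooth in $\xi$.

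By Lemma \ref{lem:rational} and the Tarski--Seidenberg theorem, $H(\xi)$ is a semialgebraic function of these coefficients. The domain of a semialgebraic map is a finite union of locally closed smooth submanifolds, on each of which the map is smooth \cite{BCR}. The preimage of one of them under $\xi\mapsto(p_\xi,q_\xi)$ has nonempty interior. So $H$ is smooth on a nonempty open set. By invariance and minimality it is smooth everywhere.
\end{proof}

\subsection{Smooth conjugacy to the geodesic flow}
We return to the general case $m\geq0$. Fix a smooth positive density $\mu$ on the smooth bundle $T\Sigma/H$, and put $b(\gamma,\cdot)=\log(\gamma^*\mu/\mu)$. Let $\Sigma^{(2)}$ be the manifold of pairs of distinct points of $\Sigma$. The group $\Gamma$ acts smoothly on $\Sigma^{(2)}\times\RR$ by
\[
\gamma(\xi,\eta,t)=(\gamma\xi,\gamma\eta,t-b(\gamma,\xi)).
\]
Write the density defined by $|\cdot|_w$ on $T_{w^+}\Sigma/H(w^+)$ as $e^{\nu(w)}\mu$. By (\ref{eq:pinch}), $\nu$ increases along geodesics at a rate between $k(2-\eps)$ and $k(2+\eps)$. So $w\mapsto(w^+,w^-,\nu(w))$ is an equivariant homeomorphism $Y\to\Sigma^{(2)}\times\RR$. Hence $V=\Gamma\bs(\Sigma^{(2)}\times\RR)$ is a closed smooth manifold.

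Translation in $t$ defines a smooth flow $\psi$ on $V$. Topologically it is a time change of the geodesic flow, so it is transitive. Its normal bundle is $T_\xi\Sigma\oplus T_\eta\Sigma$. For the norms $|\cdot|_w$ and $|\cdot|_{\bar w}$, the first summand is uniformly expanded and the second is uniformly contracted. A nonsingular flow on a closed manifold which is hyperbolic on its normal bundle is Anosov \cite{Do}. So $\psi$ is Anosov.

\begin{lemma}\label{lem:u}
There is a $C^\infty$ function $u$ on $\Sigma^{(2)}$ such that
\[
u(\gamma\xi,\gamma\eta)=u(\xi,\eta)+b(\gamma,\xi)+b(\gamma,\eta)\qquad(\gamma\in\Gamma).
\]
It tends to $-\infty$ as $\xi\to\eta$.
\end{lemma}
\begin{proof}
A partition of unity gives a smooth function $\beta$ on $\Sigma^{(2)}\times\RR$ with this transformation rule. Then $\partial_t\beta$ descends to $V$. Its integral over a closed orbit is $b(\gamma,\xi)+b(\gamma,\eta)$, for some $\gamma$ fixing $\xi$ and $\eta$. This is zero by Lemma \ref{lem:det}. By Theorem \ref{thm:Liv}, $\partial_t\beta=\partial_t\beta'$ for a smooth $\Gamma$-invariant function $\beta'$. Put $u=\beta-\beta'$.

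The function $u(w^+,w^-)+\nu(w)+\nu(\bar w)$ is $\Gamma$-invariant, hence bounded. Given $(\xi,\eta)$, choose $w$ with these endpoints whose foot point is closest to $o\in X$, say at distance $T$. Each of $w$ and $\bar w$ is within bounded distance of the $\varphi^T$-image of the vector at $o$ with the same forward endpoint. By uniformity, $\nu(w)$ and $\nu(\bar w)$ are at least $k(2-\eps)T-O(1)$. Finally, $T\to\infty$ as $\xi\to\eta$.
\end{proof}

Let $d_\xi u$ be the differential of $u$ in the first variable. The form $\alpha=dt+d_\xi u$ is invariant under $\Gamma$ and $\psi$, and $\alpha(\partial_t)=1$. So the strong unstable and stable subbundles of $\psi$ are the intersections of $\ker\alpha$ with $T_\xi\Sigma\oplus\RR\partial_t$ and $T_\eta\Sigma\oplus\RR\partial_t$. They are $C^\infty$.

\begin{lemma}
$\alpha$ is a contact form.
\end{lemma}
\begin{proof}
We must show that the $\Gamma$-invariant pairing $\omega(v,y)=\partial_v\partial_yu$ of $T_\xi\Sigma$ with $T_\eta\Sigma$ is nondegenerate. By uniformity, $\omega(v,y)=O(|v|_w|y|_{\bar w})$ for every $w$ with endpoints $(\xi,\eta)$. Letting $w$ tend to either end of the geodesic, we see that $\omega$ vanishes on $H(\xi)\times F(\eta,\xi)$ and on $F(\xi,\eta)\times H(\eta)$. So if $\omega$ is degenerate at $(\xi,\eta)$, then $\omega(\cdot,y)=0$ for a nonzero $y$ in $H(\eta)$ or in $F(\eta,\xi)$.

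For any $y\in T_\eta\Sigma$, put $f_y=\partial_yu(\cdot,\eta)$. By uniformity, $\|f_y\|_{w_n,j}=O(|y|_{\varphi^n\bar w})$ for $j\geq1$. By Lemma \ref{lem:degree}, $f_y\circ\Phi_w$ has weighted degree at most $2$, and at most $1$ if $y\in H(\eta)$.

Suppose that $\omega(\cdot,y)=0$ at $\xi$ for a nonzero $y\in H(\eta)$. Then $f_y$ is constant. Consider the subspaces $E(\eta')=\{y'\in T_{\eta'}\Sigma\mid f_{y'}\text{ is constant}\}$. Their dimension is upper semicontinuous and $\Gamma$-invariant, hence constant. Locally they are the common kernels of finitely many smooth one-forms, so they form a nonzero smooth subbundle. Take a short arc tangent to $E$ from $\eta$ to a point $\eta'\neq\eta$. Then $u(\cdot,\eta)-u(\cdot,\eta')$ is constant off this arc. This contradicts the last assertion of Lemma \ref{lem:u}.

Suppose that $\omega(\cdot,y)=0$ at $\xi$ for a nonzero $y\in F(\eta,\xi)$. Let $C$ be the circle through $\xi$ and $\eta$ tangent to $y$, and restrict $\omega$ to vectors tangent to $C$ at pairs of distinct points. For $y'\in T_{\eta'}C$, the function $f_{y'}$ is affine on the $\eta'$-line $C\setminus\{\eta'\}$. So whether the restriction vanishes at $(\xi',\eta')$ does not depend on $\xi'$. By symmetry, it does not depend on $\eta'$ either. Hence the restriction vanishes identically, and $u(\cdot,\eta)-u(\cdot,\xi)$ is locally constant on $C\setminus\{\xi,\eta\}$. This again contradicts Lemma \ref{lem:u}.
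\end{proof}

Theorem \ref{thm:BFL} now applies to $\psi$. Let $X'$ be the universal cover of the locally symmetric manifold which it provides. Since $d\geq2$, both $\Sigma^{(2)}\times\RR$ and $T^1X'$ are simply connected. So we obtain a $C^\infty$ diffeomorphism between them which preserves oriented orbits. It is equivariant under an isomorphism from a finite index subgroup $\Gamma_1$ of $\Gamma$ onto a cocompact lattice of isometries of $X'$. It preserves the weak stable foliations, so it induces an equivariant $C^\infty$ diffeomorphism $\Sigma\to\partial X'$ of their leaf spaces.

By Mostow's rigidity theorem \cite{Mo}, the isomorphism of lattices is induced by a homothety $X\to X'$. We thus get a $\Gamma_1$-equivariant $C^\infty$ diffeomorphism $\Sigma\to S$. As a continuous equivariant self-map of $\partial X$, it is the identity. This proves Theorem \ref{thm:pinched}, and with it Theorem \ref{thm:main}.

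\end{document}
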